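\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ms}{ms}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[tm]{Definition}
\newtheorem{remark}[tm]{Remark}
\numberwithin{equation}{section}

\title[Counting elliptic curves by conductor]{Counting elliptic curves with prescribed level structures by conductor over number fields}
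\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bruin and Najman counted the elliptic curves of bounded height with prescribed torsion over an arbitrary number field. We count them by conductor. Let $T$ be any of the fourteen groups of order at least $5$ whose modular curve has genus $0$, and let $K$ be any number field over which $T$ occurs. We prove that the number of elliptic curves over $K$ with torsion subgroup $T$ and conductor of norm at most $X$ is asymptotic to $cX^{2/d}$, where $d$ is the number of cusps. The same holds for every level structure whose moduli stack is a projective line, under a condition on the degrees of the cusps. The proof is unconditional. It combines the Szemer\'edi--Trotter theorem with Thue's method.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. By Shafarevich's theorem, only finitely many elliptic curves over $K$ have conductor of norm at most $X$. One would like to know how many of them have a given torsion subgroup or, more generally, a given level structure. With the naive height in place of the conductor, this was studied by Harron and Snowden \cite{HS} over $\Q$ and by Bruin and Najman \cite{BN} over number fields; see also \cite{CKV,Ph}. Counting by height is a lattice point problem. Counting by conductor is not, because the established bounds leave room for curves of conductor $X$ whose height is exponential in a power of $X$.

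We use the notation of \cite{BN}. For a subgroup $G$ of $\GL_2(\Z/n\Z)$, let $K_G\subseteq\Q(\zeta_n)$ be the fixed field of $\det G$. Let $Y_G$ be the moduli stack over $K_G$ of elliptic curves with $G$-level structure, and let $X_G$ be its compactification. For a finite extension $K$ of $K_G$, let $\cE_{G,K}$ be the set of isomorphism classes of elliptic curves over $K$ that come from $Y_G(K)$. When $K_G=\Q$, these are the curves whose mod~$n$ Galois image is conjugate to a subgroup of $G$. Writing $N(E)$ for the norm of the conductor of $E$, we put
$$
C_{G,K}(X)=\#\{E\in\cE_{G,K}\mid N(E)\le X\}.
$$
We treat the case where the stack $X_G$ is a projective line. Its $j$-map then has degree $12e(G)$, where $e(G)$ is the reduced degree of \cite[Definition~4.2]{BN}.

\begin{tm}\label{thm:intro}
Suppose that $X_G$ is isomorphic to $\P^1$ over $K$. Suppose that its cusps, as closed points over $K$, have degree at most $3$, and that the number of cusps of degree $1$ exceeds the number of cusps of degree $3$ by at least $2$. Then there is a constant $c>0$ such that
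$$
C_{G,K}(X)\sim c\,X^{1/(e(G)+1)}\quad\text{as }X\to\infty.
$$
\end{tm}

The constant is given in Theorem~\ref{thm:final}. The condition on the cusps holds whenever $K$ contains $\zeta_n$. For torsion subgroups it is no restriction at all.

\begin{tm}\label{thm:torsion}
Let $T=\Z/m\Z\times\Z/n\Z$, with $m\mid n$, be a group of order at least $5$ such that $X_1(m,n)$ has genus $0$, and let $d$ be the number of geometric cusps of $X_1(m,n)$. For every number field $K$ containing $\zeta_m$ there is a constant $c>0$ such that
$$
\#\{E/K\mid E(K)_{\mathrm{tor}}\cong T,\ N(E)\le X\}\sim c\,X^{2/d}\quad\text{as }X\to\infty,
$$
where curves are counted up to isomorphism.
\end{tm}

The fourteen groups and their exponents are listed in Table~\ref{table}. The assumption $\zeta_m\in K$ is forced by the Weil pairing.

Shankar, Shankar and Wang \cite{SSW} counted elliptic curves over $\Q$ by conductor, and Xiao \cite{Xiao} those with a point of order $2$. Both papers impose restrictions that bound the height in terms of the conductor. Chan and Koymans \cite{CK} counted all elliptic curves over $\Q$ by discriminant assuming the $abc$ conjecture. Jeong, Oh and Park \cite{JOP} counted them by conductor assuming Vojta's conjecture for certain varieties of arbitrarily large dimension.

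The closest work is that of Barquero-Sanchez \cite{BS}. For $K=\Q$ and each of Mazur's non-trivial groups, he proves the asymptotic formula by conductor under a hypothesis that \cite{JOP} derives from Vojta's conjecture. Without hypothesis, he counts the curves whose height exceeds the typical value by at most a small power of $X$. Theorem~\ref{thm:torsion} removes the hypothesis for the ten of Mazur's groups that have order at least $5$, and it holds over every number field. Proofs of the $abc$ conjecture and of a form of Vojta's conjecture were announced by OpenAI in December 2026, and according to \cite[\S1.6]{BS} they are still being examined. We make no use of them.

Our curves are parametrized by $t\in\P^1(K)$. Up to a bounded factor, the conductor is the radical of $F(t)$ for a binary form $F$ of degree $d=2e(G)+2$. The main term comes from points of height about $X^{1/d}$, and the difficulty is to show that points of larger height are negligible (Theorem~\ref{thm:sparse}).

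When the height is at most a power of $X$, we count points by prescribing some of the primes dividing $F(t)$. For a factor of $F$ of degree $2$, this is the argument behind the classical exponent $2/3$ for exceptions to the $abc$ conjecture; see \cite{BBLT} and compare \cite{Kane}. For an irreducible cubic factor, which occurs for $\Z/7\Z$ and $\Z/9\Z$, that argument loses a power of $X$. We recover the loss by reading a factorization in the cubic field as an incidence between a point and a line. These bounds have the size of the main term, and multiplicative congruences then give a saving.

For larger heights we use Thue's method, after a reduction to a number of the form $\alpha\beta^{-k}$ in the manner of Bombieri \cite{Bo}. In the $p$-adic setting this method normally loses a power of $p$. We avoid the loss by multiplying many hypothetical points together.

\begin{remark}
For $K=\Q$, Theorem~\ref{thm:sparse} and the unconditional \cite[Theorem~1.3]{BS} together give Theorem~\ref{thm:torsion} with an error term $O(X^{2/d-\delta})$ for some $\delta>0$.
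\end{remark}

\begin{remark}
Put $e=e(G)$, and let $S_K$ be the size function of \cite{BN}. Theorem~\ref{thm:sparse} and \cite[Corollary~6.5]{BN} show that for every $\eps>0$ there is $\delta>0$ such that all but a proportion $O(X^{-\delta})$ of the curves in Theorem~\ref{thm:intro} satisfy $S_K(E)^{12}\le X^{6e/(e+1)+\eps}$. For curves over $\Q$ ordered by height, the typical Szpiro ratio was found by Chan \cite{Chan}.
\end{remark}

\section{Radical functions}

For a place $v$ of a number field, $|\ |_v$ denotes the normalized absolute value, so that the product formula holds. The height of $t=(t_0:t_1)\in\P^1(K)$ is $H(t)=\prod_v\max\{|t_0|_v,|t_1|_v\}$.

\begin{definition}
A binary form $F$ over $K$ is \emph{admissible} if it is squarefree of degree $d\ge4$, its irreducible factors have degree at most $3$, and it has at least two more linear factors than irreducible cubic factors.
\end{definition}

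We fix an admissible form $F$ and let $U\subset\P^1$ be the complement of its zeros. Let $S$ be a finite set of places, containing the Archimedean ones, outside which the irreducible factors of $F$ are integral and the discriminant of $F$ is a unit. Put
$$
\phi_v(t)=\frac{|F(t_0,t_1)|_v}{\max\{|t_0|_v,|t_1|_v\}^d}.
$$
For $t\in U(K)$ and $\fp\notin S$ we write $\phi_\fp(t)=\N\fp^{-e_\fp(t)}$, and we define
$$
\cP(t)=\{\fp\notin S\mid e_\fp(t)>0\},\qquad R(t)=\prod_{\fp\in\cP(t)}\N\fp.
$$
Implied constants may depend on $K$, $F$ and $S$. The following theorem is proved in Sections~\ref{sec:setup}--\ref{sec:large}.

\begin{tm}\label{thm:sparse}
For every $\lambda_0>1/d$ there is $\delta>0$ such that
$$
\#\{t\in U(K)\mid R(t)\le X,\ H(t)\ge X^{\lambda_0}\}\ll X^{2/d-\delta}.
$$
\end{tm}

\begin{definition}
A \emph{radical function} on $U(K)$ is a function of the form $\widetilde R(t)=R(t)\prod_{v\in S}\kappa_v(t)$, where each $\kappa_v\colon\P^1(K_v)\to\R_{>0}$ is locally constant.
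\end{definition}

Put $g_v=\kappa_v\phi_v$ for $v\in S$ and $g_\fp=\min\{1,\N\fp\cdot\phi_\fp\}$ for $\fp\notin S$. The product formula gives
\begin{equation}\label{eq:product}
\widetilde R(t)=H(t)^d\prod_v g_v(t).
\end{equation}
Let $\omega_v$ be the probability measure on $\P^1(K_v)$ induced by Haar measure on $\{|t_0|_v,|t_1|_v\le1\}$. By Schanuel \cite{Sch}, the number of points of height at most $B$ is asymptotic to $c_KB^2$. By Peyre \cite{Peyre}, these points are equidistributed for $\prod\omega_v$ in any finite product of the spaces $\P^1(K_v)$. A thin set contains $o(B^2)$ of them \cite[Chapter~13]{Serre}.

\begin{tm}\label{thm:count}
For every radical function $\widetilde R$ we have
$$
\#\{t\in U(K)\mid\widetilde R(t)\le X\}\sim c_K\Bigl(\prod_v\int_{\P^1(K_v)}g_v^{-2/d}\,d\omega_v\Bigr)X^{2/d}.
$$
The points of any fixed thin set contribute $o(X^{2/d})$.
\end{tm}

Each integral is finite because $F$ is squarefree and $2/d<1$. The factor at $\fp\notin S$ is $1+O(\N\fp^{2/d-2})$, so the product converges to a positive number. To deduce Theorem~\ref{thm:count} from Theorem~\ref{thm:sparse} we need a sieve estimate of the kind used by Greaves \cite{Gr}.

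\begin{lemma}\label{lem:tail}
Let $B\ge2$ and $Y,Z\ge1$. Among the points $t\in U(K)$ with $H(t)\le B$,
\begin{enumerate}
\item[(i)] $O(B^2/Y+B^{3/2})$ have $e_\fp(t)\ge2$ for some $\fp\notin S$ with $\N\fp>Y$;
\item[(ii)] $O(B^2Z^{-3/4}+B^{5/3})$ have $\prod_vg_v(t)\le1/Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q_v=2$ for $v\in S$ and $q_\fp=\N\fp$ for $\fp\notin S$. A \emph{pattern} is a family $n=(n_v)$ of non-negative integers with finite support, such that $n_\fp\ne1$ for $\fp\notin S$. Let $s(n)$ be the size of its support and put $Q(n)=\prod q_v^{n_v}$. We say that $t$ satisfies $n$ if $\phi_v(t)\le q_v^{-n_v}$ whenever $n_v>0$. We claim that the number of points of height at most $B$ satisfying $n$ is
\begin{equation}\label{eq:box}
O\bigl(d^{s(n)}(1+B^2/Q(n))\bigr).
\end{equation}
We measure distances in $\P^1(K_v)$ by $|t_0t_1'-t_1t_0'|_v/(\max_i|t_i|_v\max_i|t_i'|_v)$. The product over all $v$ of the distances between distinct points $t,t'$ is $1/(H(t)H(t'))$. The zeros of $F$ are simple, and they remain so modulo each $\fp\notin S$. Hence the points satisfying $n$ lie in $O(d^{s(n)})$ boxes $\prod_vI_v$ with $\prod_v\operatorname{diam}I_v\ll1/Q(n)$. At one Archimedean place, cut $I_v$ into $O(M)$ pieces of diameter at most $\operatorname{diam}(I_v)/M$. If $M$ is a large multiple of $1+B^2/Q(n)$, each new box contains at most one point of height at most $B$. This proves \eqref{eq:box}.

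If $e_\fp(t)\ge2$, then $\fp^2$ divides the value of a single irreducible factor of $F$, so $\N\fp\ll B^{3/2}$. Summing \eqref{eq:box} over these primes gives (i).

Let $D(n)$ be $Q(n)$ divided by the product of the $\N\fp$ with $\fp\notin S$ and $n_\fp>0$. Their Euler products show that the sums
$$
\sum_nd^{s(n)}Q(n)^{-2/3}\qquad\text{and}\qquad\sum_nd^{s(n)}D(n)^{3/4}Q(n)^{-1}
$$
converge. Let $t$ be as in (ii), and let $n$ be the largest pattern it satisfies. Then $D(n)\gg Z$. By \eqref{eq:box}, the points with $Q(n)\le B^2$ number $O(B^2Z^{-3/4})$. By (i) we may discard the points for which $n$ involves a prime outside $S$ of norm greater than $B^{1/2}$. For the remaining points we can lower $n$ in steps, each of which divides $Q$ by at most $B$. So they satisfy a pattern with $B<Q\le B^2$, and by \eqref{eq:box} they number $O(B^{2-1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
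Let $A\ge2$ and $B=AX^{1/d}$. If $\widetilde R(t)\le X$ and $B/2<H(t)\le B$, then $\prod g_v(t)\le(2/A)^d$ by \eqref{eq:product}. Since $d\ge4$, Lemma~\ref{lem:tail}(ii) shows that there are $O(X^{2/d}/A+B^{5/3})$ such points. We sum dyadically up to $B=X^{11/(10d)}$ and apply Theorem~\ref{thm:sparse} beyond that. It follows that the points with $H(t)>AX^{1/d}$ contribute $O(X^{2/d}/A)+o(X^{2/d})$. This already gives the assertion about thin sets.

Let $g$ be the product of the $g_v$ over $v\in S$ and the primes of norm at most $Y$. By Lemma~\ref{lem:tail}(i), we have $\widetilde R=H^dg$ at all but $O(A^2X^{2/d}/Y)+o(X^{2/d})$ of the points of height at most $AX^{1/d}$. The function $\min\{A,g^{-1/d}\}$ is continuous, so equidistribution gives
$$
\#\bigl\{t\bigm|H(t)\le X^{1/d}\min\{A,g(t)^{-1/d}\}\bigr\}\sim c_KX^{2/d}\int\min\{A,g^{-1/d}\}^2\,\textstyle\prod d\omega_v.
$$
We now let $Y\to\infty$ and then $A\to\infty$.
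\end{proof}

\section{Large sets of points with small radical}\label{sec:setup}

We prove Theorem~\ref{thm:sparse} by contradiction. In this section we set up the argument.

Let $L$ be the splitting field of $F$. We also write $S$ for the set of places above $S$ in any field between $K$ and $L$. We change coordinates, scale $F$ and enlarge $S$; this alters $H$ by a bounded factor and does not increase $R$. We may then assume that $f(x)=F(x,1)$ is monic of degree $d$, that its roots are $S$-integral and differ by $S$-units, and that the ring of $S$-integers of each intermediate field is principal. In particular, $L/K$ is unramified outside $S$. We discard the point $\infty$ and regard $t$ as an element of $K$.

For a place $w$ of $L$ put $\|x\|_w=|x|_w^{1/[L:K]}$ and $\ell_w(x)=\max\{0,-\log\|x\|_w\}$. For $x\in L^\times$ put
$$
h(x)=\sum_w\ell_w(x)=\frac12\sum_w\bigl|\log\|x\|_w\bigr|.
$$
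This extends $\log H$, and we have Liouville's inequality
\begin{equation}\label{eq:liouville}
\sum_w\ell_w(x-y)\le h(x)+h(y)+O(1)\qquad(x\ne y).
\end{equation}
The symbol $O_S(1)$ denotes a bounded quantity that vanishes for $w\notin S$.

For each intermediate field $K'$ and each prime $P\notin S$ of $K'$, we fix $\pi_P\in\OO_{K'}$ that generates $P$ outside $S$ and has all its complex conjugates $O(\N P^{1/[K':\Q]})$. This is possible by the finiteness of the class group and the unit theorem. Note that $h(\pi_P)\ll\log\N P$.

Gy\H{o}ry \cite{Gy} proved that for $x\in L\setminus\{0,1\}$ the height $h(x)$ is bounded by a constant times a fixed power of $\prod\N w$. Here the product is over the finite places at which $x$ or $1-x$ is not a unit. Applied to the cross-ratio of $t$ and three roots of $f$, this gives
\begin{equation}\label{eq:baker}
h(t)\ll R(t)^{O(1)}.
\end{equation}

\emph{Until the end of Section~\ref{sec:large} we assume that Theorem~\ref{thm:sparse} is false.} Then there is a sequence of values $X\to\infty$, and for each of them a finite set $\cA$ of at least $X^{2/d-o(1)}$ points with $R(t)\le X$ and $H(t)\gg X^{\lambda_0}$. All sets below depend on $X$. All limits and $o$-terms refer to this sequence and are uniform in $t$.

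\begin{definition}
A set has \emph{exponent at least $y$} if it has at least $X^{y-o(1)}$ elements. To \emph{refine} a set is to divide it into $X^{o(1)}$ classes, keep the largest class, and possibly pass to a subsequence of the $X$.
\end{definition}

Refining preserves lower bounds for the exponent. Given countably many bounded functions of $t$, we can refine so that each converges uniformly to a constant. To do so, sort the points by the values of the first $n$ functions up to $1/n$, with $n$ growing slowly with $X$, and take a diagonal subsequence. We do this tacitly whenever we speak of the limit of such a function.

By \eqref{eq:baker}, the values $h(t)$ lie in $O(\log^2X)$ intervals whose endpoints have ratio $1+1/\log X$. After refining, we therefore have
$$
h(t)=(1+o(1))h_0\quad(t\in\cA),\qquad \frac{h_0}{\log X}\to\lambda\in(1/d,\infty]
$$
for some $h_0=h_0(X)$.

Each $\cP(t)$ has $O(\log X/\log\log X)$ elements. For $\fp\in\cP(t)$, Hensel's lemma gives a unique root of $f$ in $K_\fp$ that is congruent to $t$. For every prime that occurs, choose one root $\rho_\fp\in K_\fp$ at random. A given $t$ agrees with these choices at all of its primes with probability at least $d^{-\#\cP(t)}=X^{-o(1)}$. So we may assume that
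$$
\operatorname{ord}_\fp(t-\rho_\fp)=e_\fp(t)\qquad(t\in\cA,\ \fp\in\cP(t)),
$$
where $\rho_\fp$ does not depend on $t$.

By a \emph{factor} we mean a monic divisor of $f$ in $K[x]$. A prime $\fp$ \emph{belongs to} the factor $g$ if $g(\rho_\fp)=0$, and $\cP_g(t)$ denotes the set of such primes in $\cP(t)$. A place $w\mid\fp$ of $L$ is \emph{attached to} the root $\theta$ of $f$ that equals $\rho_\fp$ in $L_w$. If $\fp$ belongs to an irreducible factor $g$, Galois conjugation shows that the places above $\fp$ are divided equally among the roots of $g$.

\begin{definition}
The \emph{weight} and the \emph{mass} of $\fp\in\cP(t)$ are
$$
\wt(\fp)=\frac{\log\N\fp}{\log X},\qquad\ms(\fp)=\frac{e_\fp(t)\log\N\fp}{h_0}.
$$
Both are extended additively to sets of primes.
\end{definition}

We have $\wt\cP(t)\le1$. Let $W_g$ be the limit of $\wt\cP_g(t)$. Put $\sigma_g(t)=h_0^{-1}\sum_{g(\theta)=0}\sum_{w\in S}\ell_w(t-\theta)$. Since $h(t-\theta)=h(t)+O(1)$, we have
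\begin{equation}\label{eq:mass}
\sigma_g(t)+\ms\cP_g(t)=\deg g+o(1).
\end{equation}

The next lemma is Mahler's device of rounding local proximities.

\begin{lemma}\label{lem:round}
Let $\Sigma$ be a set of primes outside $S$ of weight at most $1$, and let $\Omega$ be the set of places of $L$ that lie in $S$ or above $\Sigma$. Uniformly in $\Sigma$, the set $\cA$ can be divided into $X^{o(1)}$ classes with the following property. For each class there are numbers $m_{\theta,w}\ge0$, indexed by the roots $\theta$ and by $w\in\Omega$, such that all $t$ in the class satisfy
$$
m_{\theta,w}\le\ell_w(t-\theta),\qquad\sum_\theta\sum_{w\in\Omega}\bigl(\ell_w(t-\theta)-m_{\theta,w}\bigr)=o(h_0).
$$
If $\lambda<\infty$, we may also assume that $e_\fp(t)$ is constant on each class for all $\fp\in\Sigma$.
\end{lemma}

\begin{proof}
There are at most $s$ pairs $(\theta,w)$, for some $s\asymp\log X/\log\log X$. Round each $\ell_w(t-\theta)$ down to a multiple of $h_0/\log X$. The total error is at most $sh_0/\log X=o(h_0)$. The result is described by $s$ non-negative integers with sum $O(\log X)$, and there are $\binom{s+O(\log X)}{s}=X^{o(1)}$ such vectors. If $\lambda<\infty$, then $\sum e_\fp(t)\ll\log X$, and the same count applies to the $e_\fp(t)$.
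\end{proof}

Suppose that $\cA'\subseteq\cA$ has exponent at least $y$, and that we are given sets $\Sigma(t)\subseteq\cP(t)$ of weight at most $x+o(1)$. There are at most $X^{x+o(1)}$ such sets. Hence $\cA'$ has a subset of exponent at least $y-x$ on which $\Sigma(t)$ is constant and which lies in one class of Lemma~\ref{lem:round}. We call passing to this subset \emph{fixing} $\Sigma(t)$. A point can be $w$-adically close to only one root, so any two points of the subset satisfy
\begin{equation}\label{eq:close}
\ell_w(t-t')\ge\sum_\theta m_{\theta,w}-O_S(1)\qquad(w\in\Omega).
\end{equation}

Finally, given distinct roots $\theta_1,\theta_2$, we put
$$
u(t)=\frac{t-\theta_1}{t-\theta_2}.
$$
Let $\gamma(\fp)$ be the product of the $\pi_w$ with $w\mid\fp$ attached to $\theta_1$, divided by the product of those attached to $\theta_2$. Put $\gamma(\Sigma)=\prod_{\fp\in\Sigma}\gamma(\fp)$. Then $h(\gamma(\fp))\ll\log\N\fp$, and
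\begin{equation}\label{eq:factor}
u(t)=(\text{an $S$-unit})\cdot\prod_{\fp\in\cP(t)}\gamma(\fp)^{e_\fp(t)},\qquad\sum_{w\notin S}\bigl|\log\|\gamma(\fp)\|_w\bigr|\le\log\N\fp.
\end{equation}
We also have the identity
\begin{equation}\label{eq:cross}
\frac{u(t)}{u(t')}-1=\frac{(\theta_1-\theta_2)(t-t')}{(t-\theta_2)(t'-\theta_1)}.
\end{equation}
After fixing $\Sigma(t)$, it gives
\begin{equation}\label{eq:uclose}
\ell_w\Bigl(\frac{u(t)}{u(t')}-1\Bigr)\ge\sum_{\theta\ne\theta_1,\theta_2}m_{\theta,w}-O_S(1)\qquad(w\in\Omega).
\end{equation}

\section{Points of polynomial height}\label{sec:poly}

In this section we assume $\lambda<\infty$. The $S$-unit in \eqref{eq:factor} then has height $O(\log X)$, and there are only $X^{o(1)}$ such $S$-units.

We will sometimes \emph{fix a residue of weight $x$}, where $x>0$. Each $t$ is non-integral, or has $e_\fq(t)>0$, at only $O(1)$ primes $\fq$ of norm between $X^x$ and $2X^x$. So for some such $\fq$, a set of exponent at least $y$ has a subset of exponent at least $y-x$ whose elements are $\fq$-integral, are congruent modulo $\fq$, and have $e_\fq(t)=0$. Fixing a residue means passing to this subset.

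\begin{lemma}\label{lem:pair}
Every factor $g$ of degree $2$ has $W_g\ge2/d$.
\end{lemma}

\begin{proof}
Fix $\cP_g(t)$, and form $u$ from the two roots of $g$. By \eqref{eq:factor}, only $X^{o(1)}$ values of $u(t)$ remain, and $u(t)$ determines $t$.
\end{proof}

For cubic factors we use the complex Szemer\'edi--Trotter theorem \cite{Toth,Zahl}: between $M$ points and $M'$ lines in $\P^2(\C)$ there are $O((MM')^{2/3}+M+M')$ incidences.

\begin{lemma}\label{lem:cubic}
Every irreducible cubic factor $g$ has $W_g\ge3/d$.
\end{lemma}

\begin{proof}
Suppose that $W=W_g<3/d$. Let $\theta$ be a root of $g$, and put $K'=K(\theta)$ and $\Pi=K+K\theta$. Write $t=t_0/t_1$ with coprime $S$-integers of height $O(\log X)$. For $\fp\in\cP_g(t)$, the root $\rho_\fp$ determines a prime of $K'$ of norm $\N\fp$; let $\pi_\fp$ be its chosen generator. Then
$$
t_0-\theta t_1=\epsilon\prod_{\fp\in\cP_g(t)}\pi_\fp^{e_\fp(t)},
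$$
where $\epsilon$ is an $S$-unit of height $O(\log X)$. We refine so that $\epsilon$ is constant. We identify $K'^\times/K^\times$ with $\P^2(K)$, and note that the class of $t_0-\theta t_1$ determines $t$. Let $y$ be the limit of the largest weight of a prime in $\cP_g(t)$.

Suppose first that $y\le2W/3$. Take the primes of $\cP_g(t)$ in decreasing order of weight until they make up at least a third of the total. This splits $\cP_g(t)$ into two parts, with limiting weights $x$ and $W-x$ that are both at most $2W/3$. Accordingly $t_0-\theta t_1=\xi\eta$. By Lemma~\ref{lem:round}, there are at most $X^{x+o(1)}$ values of $\xi$ and at most $X^{W-x+o(1)}$ values of $\eta$.

The relation $\xi\eta\in\Pi$ says that the point $[\xi]$ lies on the line $\eta^{-1}\Pi$. This line determines $[\eta]$: an element of $K'\setminus K$ cannot preserve $\Pi$, since $\Pi$ would then be a vector space over $K'$. So the incidence determines $t$. The Szemer\'edi--Trotter theorem gives $\#\cA\le X^{2W/3+o(1)}$, a contradiction.

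Now suppose that $y>2W/3$. The exponent $e$ of the largest prime $\fp$ of $\cP_g(t)$ is bounded, so we may take it to be constant. Fix the other primes of $\cP_g(t)$. This leaves a set of exponent at least $z=2/d-W+y$, on which $t_0-\theta t_1=\xi\pi_\fp^e$ with $\xi$ constant. Our assumptions give
$$
z>y-W/3>y/2,\qquad z>y-1/d>y-\lambda.
$$

Let $e\ge2$. Write $\Pi$ as the kernel of $\eta\mapsto\Tr_{K'/K}(b\eta)$. Then $[\pi_\fp]$ lies on the curve $\Tr_{K'/K}(b\xi\eta^e)=0$. Over $L$ this is a smooth diagonal plane curve of degree $e$, so it meets each line in at most $e$ points. The point $[\pi_\fp]\in\P^2(K)$ determines $t$ and has height at most $B=X^{y/3+o(1)}$. By Siegel's lemma \cite{BV} it lies on a line of height $O(B^{1/2})$, and by \cite{Sch} there are $O(B^{3/2})$ such lines. Hence $z\le y/2$, a contradiction.

Let $e=1$. Fix a residue of weight $x$ with $\max\{0,y-\lambda\}<x<z$. At least two points $t\ne t'$ remain. By \eqref{eq:mass} and \eqref{eq:close},
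$$
\sum_w\ell_w(t-t')\ge(3\lambda-y+x-o(1))\log X.
$$
As $3\lambda-y+x>2\lambda$, this contradicts \eqref{eq:liouville}.
\end{proof}

There are at least two linear factors, and by Lemma~\ref{lem:pair} their average weight is at least $1/d$. Since $W_f\le1$, all the inequalities just proved are equalities. In particular,
\begin{equation}\label{eq:equal}
W_g=2/d\quad\text{for every factor $g$ of degree }2.
\end{equation}
If there are at least three linear factors, each of them therefore has weight $1/d$.

Let $\cP_{g,j}(t)$ be the set of $\fp\in\cP_g(t)$ with $e_\fp(t)=j$, and let $a_{g,j}$ be the limit of its weight. The primes with $e_\fp(t)>k$ have total weight at most $d\lambda/k+o(1)$. Hence $W_g=\sum_ja_{g,j}$. By \eqref{eq:mass}, the number
$$
r_g=\lambda\deg g-\sum_jja_{g,j}
$$
is non-negative.

\begin{lemma}\label{lem:congruence}
Let $g$ be a factor of degree $2$, and let $g'$ be an irreducible factor coprime to $g$.
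\begin{enumerate}
\item[(i)] We have $r_{g'}=0$.
\item[(ii)] If $k\ge2$ and $a=a_{g',k}>0$, then $a_{g,j}\le a$ for all $j$.
\item[(iii)] With $a$ as in (ii), we have $a_{g,j_1}+a_{g,j_2}+a_{g,j_3}\le2a$ for all distinct $j_1,j_2,j_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form $u$ and $\gamma$ from the roots of $g$, and put $\gamma_j(t)=\gamma(\cP_{g,j}(t))$. Let $J$ be a finite set of positive integers, and put $y=\sum_{j\in J}a_{g,j}$. Fix the primes of $\cP_g(t)$ with $e_\fp(t)\notin J$. Refine so that the $S$-unit in \eqref{eq:factor} is constant, and so that $\log\|\gamma_j(t)\|_w$ varies by at most $1$ for $j\in J$ and $w\in S$. By \eqref{eq:equal} and \eqref{eq:factor}, we obtain a set of exponent at least $y$ on which
\begin{equation}\label{eq:free}
u(t)=u_0\prod_{j\in J}\gamma_j(t)^j,\qquad h\Bigl(\frac{\gamma_j(t)}{\gamma_j(t')}\Bigr)\le(a_{g,j}+o(1))\log X,
\end{equation}
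with $u_0$ constant.

First take $J=\{j\}$. We claim that there cannot be sets $\Sigma(t)\subseteq\cP_{g'}(t)$ and numbers $z,z'$ with $z<\min\{y,z'\}$ such that
$$
\wt\Sigma(t)\le z+o(1),\qquad\lambda\bigl(\sigma_{g'}(t)+\ms\Sigma(t)\bigr)\ge z'-o(1).
$$
Suppose there are. Fix $\Sigma(t)$, and fix a residue of weight $x$ with $\max\{0,y-z'\}<x<y-z$. A set of positive exponent remains. By \eqref{eq:cross} and \eqref{eq:uclose}, there are numbers $V_w\ge0$, supported on $o(\log X)$ places, such that on this set
$$
\ell_w\bigl((\gamma_j(t)/\gamma_j(t'))^j-1\bigr)\ge V_w,\qquad\sum_wV_w\ge(z'+x-o(1))\log X.
$$
Choose one point $t^*$ of the set. For each $w$ with $V_w>0$, sort the points according to the $j$-th root of unity in $\overline{L_w}$ nearest to $\gamma_j(t)/\gamma_j(t^*)$. This gives $X^{o(1)}$ classes, so some class contains two points $t\ne t'$. They satisfy $\ell_w(\gamma_j(t)/\gamma_j(t')-1)\ge V_w$, up to a bounded loss at the places dividing $j\infty$. Since $z'+x>y$, \eqref{eq:liouville} and \eqref{eq:free} force $\gamma_j(t)=\gamma_j(t')$. Then $t=t'$, which proves the claim.

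If $r_{g'}>0$, choose $j$ with $a_{g,j}>0$. The primes of $\cP_{g'}(t)$ with $e_\fp(t)>k$ contradict the claim for large $k$, with $z=d\lambda/k$ and $z'=r_{g'}$. This proves (i). If (ii) fails for some $j$, then $\Sigma(t)=\cP_{g',k}(t)$ contradicts the claim, with $z=a$ and $z'=ka$.

For (iii), take $J=\{j_1,j_2,j_3\}$ and suppose that $y>2a$. Fix $\Sigma=\cP_{g',k}(t)$. Then fix a residue of weight $x$, modulo a prime $\fq$, where $0<x<y/2-a$. The remaining set has exponent at least $y-a-x>y/2$. Its points are all congruent modulo $\fm=\fq\prod_{\fp\in\Sigma}\fp^2$. So $\prod_{j\in J}\gamma_j(t)^j$ is constant in the group $A=(\OO_L/\fm\OO_L)^\times$.

Let $\Gamma_j$ be the set of values of $\gamma_j(t)$, so that $\#\Gamma_j\le X^{a_{g,j}+o(1)}$. For a character $\chi$ of $A$ put $\widehat\Gamma_j(\chi)=\sum_{\gamma\in\Gamma_j}\chi(\gamma)$. The three values $\gamma_j(t)$ determine $t$. By orthogonality and H\"older's inequality, the number of remaining points is at most
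$$
\frac1{\#A}\sum_\chi\prod_{j\in J}|\widehat\Gamma_j(\chi^j)|\le\prod_{j\in J}\Bigl(\frac1{\#A}\sum_\chi|\widehat\Gamma_j(\chi^j)|^4\Bigr)^{1/4}\le\prod_{j\in J}\bigl(\#A[j]\cdot Q_j\bigr)^{1/4},
$$
where $Q_j$ counts the solutions of $\gamma\gamma'\equiv\gamma''\gamma'''\pmod\fm$ in $\Gamma_j$. We have $\#A[j]=X^{o(1)}$, because $\fm$ is cubefree and has $o(\log X)$ prime factors.

By (ii) and \eqref{eq:free}, the quotient $\gamma\gamma'/(\gamma''\gamma''')$ has height at most $(2a+o(1))\log X$, whereas $\log\N\fm=(2a+x+o(1))\log X$. So by \eqref{eq:liouville} each congruence is an equality. The primes occurring in $\gamma''$ and $\gamma'''$ then occur in $\gamma$ or $\gamma'$, which gives $Q_j\le X^{2a_{g,j}+o(1)}$. At most $X^{y/2+o(1)}$ points remain, a contradiction.
\end{proof}

\begin{prop}\label{prop:poly}
The case $\lambda<\infty$ is impossible.
\end{prop}

\begin{proof}
Let $g_1,g_2$ be distinct linear factors, and put $g=g_1g_2$. Let $g_3$ be a third linear factor if there is one. Otherwise admissibility provides an irreducible quadratic factor, which we take as $g_3$. In both cases $W_{g_3}=(\deg g_3)/d<\lambda\deg g_3$. Since $r_{g_3}=0$, we have $a=a_{g_3,k}>0$ for some $k\ge2$. By Lemma~\ref{lem:congruence}(ii),
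\begin{equation}\label{eq:atmost}
a_{g_1,j}+a_{g_2,j}\le a\quad\text{for all }j.
\end{equation}

For $i=1,2$ there is a factor of degree $2$ that is divisible by $g_3$ and coprime to $g_i$. Lemma~\ref{lem:congruence} for this factor shows that $\sum_jja_{g_i,j}=\lambda$, and that every non-zero $a_{g_i,j}$ with $j\ge2$ is at least $a$. By \eqref{eq:atmost}, every such number equals $a$.

As $W_g=2/d<2\lambda$, there is at least one such number, say $a_{g_1,j_1}=a$ with $j_1\ge2$. Then $\lambda\ge2a>a_{g_2,1}$, so we also have $a_{g_2,j_2}=a$ for some $j_2\ge2$. By \eqref{eq:atmost}, $j_1\ne j_2$ and $a_{g_1,j_2}=a_{g_2,j_1}=0$. Lemma~\ref{lem:congruence}(iii) gives $a_{g,j}=0$ for all other $j$. Therefore $j_1a=\lambda=j_2a$, a contradiction.
\end{proof}

\section{Points of superpolynomial height}\label{sec:large}

We now assume $\lambda=\infty$, so that $k_0=h_0/\log X$ tends to infinity.

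\begin{definition}
A family of sets $\Phi(t)\subseteq\cP(t)$ is \emph{flat} if there is a constant $\kappa\ge0$ such that
$$
\sum_{\fp\in\Phi(t)}|\ms(\fp)-\kappa\wt(\fp)|=o(1).
$$
\end{definition}

Thus the exponents $e_\fp(t)$ in a flat set are close to $\kappa k_0$ on average. Subsets of flat sets are flat. The next lemma says that the primes in a flat set need not be prescribed in order to determine $t$.

\begin{lemma}\label{lem:flat}
Let $\theta_1,\theta_2,\theta_3$ be distinct roots of $f$, and let $g$ be the smallest factor vanishing at $\theta_1$ and $\theta_2$. Let $\Sigma(t)\subseteq\cP(t)$ have weight at most $x+o(1)$, and assume the following.
\begin{enumerate}
\item[(a)] The sum of $\ell_w(t-\theta_3)$ over the places in $S$ or above $\Sigma(t)$ is $\gg h_0$.
\item[(b)] The set $\cP_g(t)\setminus\Sigma(t)$ is a disjoint union of a fixed number of flat sets.
\end{enumerate}
Then $x\ge2/d$.
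\end{lemma}

\begin{proof}
Suppose that $c=2/d-x>0$. Fix $\Sigma(t)=\Sigma$, which leaves a set $\cA'$ of exponent at least $c$. Let $\Omega$ be as in Lemma~\ref{lem:round}, and form $u$ and $\gamma$ from $\theta_1,\theta_2$. By (a) and \eqref{eq:uclose}, there are a constant $0<\eps\le1$ and numbers $V_w\ge0$ for $w\in\Omega$ such that
\begin{equation}\label{eq:V}
\sum_{w\in\Omega}V_w=\eps h_0,\qquad\ell_w\Bigl(\frac{u(t)}{u(t')}-1\Bigr)\ge V_w-O_S(1)\quad(t,t'\in\cA').
\end{equation}
We have $\log\|u(t)\|_w=\ell_w(t-\theta_2)-\ell_w(t-\theta_1)+O_S(1)$. So Lemma~\ref{lem:round} also gives
\begin{equation}\label{eq:Omega}
\sum_{w\in\Omega}\bigl|\log\|u(t)/u(t')\|_w\bigr|=o(h_0)\quad(t,t'\in\cA').
\end{equation}
Choose an integer $n$ with $nc>2[L:K]$, and put $\eta=\eps^2/(600n^2)$.

\emph{Step 1: extracting a large power.} Let $\Phi_j(t)$ be the flat sets in (b), with constants $\kappa_j$. By Dirichlet's theorem there are integers $q\ge1$ and $p_j$, independent of $X$, with $|q\kappa_j-p_j|\le\eta$ for all $j$. Put
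$$
k=\lfloor k_0/q\rfloor,\qquad\beta(t)=\prod_j\gamma(\Phi_j(t))^{p_j}.
$$
Then $|\kappa_jk_0-kp_j|\le\eta k+O(1)$ and $h_0\sim qk\log X$. By \eqref{eq:factor} and flatness, for large $X$ we have
\begin{equation}\label{eq:outside}
\sum_{w\notin\Omega}\bigl|\log\|u(t)\beta(t)^{-k}\|_w\bigr|\le\sum_j\sum_{\fp\in\Phi_j(t)}|e_\fp(t)-kp_j|\log\N\fp\le2\eta k\log X.
\end{equation}
Each $\beta(t)$ has height $O(\log X)$ and is a unit above $\Sigma$. After refining, the quotients $\beta(t)/\beta(t')$ are therefore units at all finite places of $\Omega$, and are bounded above and below at the Archimedean places.

\emph{Step 2: multiplying points together.} For $\mathbf t\in\cA'^n$, let $u(\mathbf t)$ and $\beta(\mathbf t)$ be the products of $u$ and $\beta$ over the $n$ entries. We claim that each value of $u(\mathbf t)$ is taken $X^{o(1)}$ times.

The root attached to a place does not depend on $t$, so zeros and poles outside $S$ cannot cancel in the product. Hence $u(\mathbf t)$ determines the union of the sets $\cP_g(t)$ over the entries $t$. This leaves $X^{o(1)}$ possibilities for each of these sets. Given $\cP_g(t)$, apply Lemma~\ref{lem:round} to it. Two points of $\cA'$ with this set of primes and in the same class have $h(u(t)/u(t'))=o(h_0)$. They are equal by \eqref{eq:V} and \eqref{eq:liouville}. This proves the claim, so there are at least $X^{nc-o(1)}$ tuples with distinct values $u(\mathbf t)$.

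We sort these tuples so that any two in the same class satisfy
\begin{equation}\label{eq:betaclose}
\ell_w\bigl(\beta(\mathbf t)/\beta(\mathbf t')-1\bigr)\ge V_w/k_0\qquad(w\in\Omega).
\end{equation}
A finite place requires at most $\N w\cdot\exp([L:K]V_w/k_0)$ residue classes. An Archimedean place requires $O(\exp([L:K]V_w/k_0))$ cells. In total there are $O(X^{2[L:K]})$ classes. By the choice of $n$, some class contains two tuples $\mathbf t,\mathbf t'$. Put
$$
u=\frac{u(\mathbf t')}{u(\mathbf t)}\ne1,\qquad\beta=\frac{\beta(\mathbf t)}{\beta(\mathbf t')},\qquad\alpha=u\beta^k.
$$
By \eqref{eq:V} we have $\ell_w(u-1)\ge V_w-O_S(1)$. By \eqref{eq:Omega} and \eqref{eq:outside}, and since $h(u)\le(2n+o(1))h_0$, for large $X$ we have
$$
h(\alpha)\le3n\eta k\log X,\qquad kh(\beta)\le h(u)+h(\alpha)\le3nh_0.
$$

\emph{Step 3: Thue's method.} If $\beta=1$, then $h(u)=h(\alpha)\le\eps h_0/2$, which contradicts \eqref{eq:liouville}. Otherwise we apply Lemma~\ref{lem:thue} with
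$$
D=4\lfloor\eps k/(48n)\rfloor,\qquad M=\lceil4k_0/D\rceil.
$$
For large $X$ we have $M\le50nq/\eps$. By \eqref{eq:betaclose}, the left side of the inequality in Lemma~\ref{lem:thue} is at least $\eps h_0-O(1)$. On its right side,
$$
Mh(\alpha)\le\frac{150n^2\eta}{\eps}h_0=\frac{\eps h_0}4,\qquad Dh(\beta)\le\frac{\eps h_0}4,\qquad kM=o(h_0).
$$
This is a contradiction.
\end{proof}

We now separate the primes of positive weight from the others. List $\cP(t)$ as $\fp_1(t),\fp_2(t),\dots$ in decreasing order of norm. Let $b_i$ and $\mu_i$ be the limits of the weight and the mass of $\fp_i(t)$, both taken to be $0$ if there is no $i$-th prime. When $b_i>0$, we may assume that $\fp_i(t)$ belongs to an irreducible factor depending only on $i$. Let $I=I(X)$ tend to infinity so slowly that this holds for all $i\le I$ and that
$$
\sum_{i\le I}\bigl(|\wt\fp_i(t)-b_i|+|\ms\fp_i(t)-\mu_i|\bigr)=o(1).
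$$
Call $\fp_i(t)$ \emph{large} if $i\le I$ and $b_i>0$, and \emph{small} otherwise. We will use three facts.
\begin{itemize}
\item Every small prime has weight $o(1)$.
\item For fixed $i$ with $b_i>0$, the set $\{\fp_i(t)\}$ is flat, with constant $\mu_i/b_i$.
\item For every $\eta>0$, all but a fixed number of the large primes together have weight at most $\eta+o(1)$. We call these primes the \emph{$\eta$-tail}.
\end{itemize}
Let $\cD_g(t)$ be the set of small primes in $\cP_g(t)$, listed in decreasing order of $e_\fp(t)$. Let $s_g$ be the limit of its weight.

\begin{lemma}\label{lem:small}
Let $g$ be the smallest factor vanishing at two given distinct roots of $f$. Then $s_g\ge2/d$, and $\cD_g$ is not flat on any refinement of $\cA$.
\end{lemma}

\begin{proof}
Call a root with minimal polynomial $g'$ \emph{active} if $\sigma_{g'}(t)+\ms\cD_{g'}(t)$ has a positive limit. If the root is not active, then $\cD_{g'}$ is flat with constant $0$.

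Suppose that no root is active. By \eqref{eq:mass}, every irreducible factor then has a large prime $\fp_i(t)$ with $\mu_i>0$. There are more than $d/2$ irreducible factors, because the linear ones outnumber the cubic ones. So one of these primes has $b_i<2/d$. Let $\theta_3$ be a root of its factor, and let $\theta_1,\theta_2$ be any two other roots. Let $\Sigma(t)$ consist of $\fp_i(t)$ and the $\eta$-tail. For small $\eta$ this contradicts Lemma~\ref{lem:flat}. Hence some root is active.

Let $\theta_3$ be an active root with minimal polynomial $g'$. Let $g$ be the smallest factor vanishing at two other roots. Take the shortest initial segment of $\cD_{g'}(t)$ of weight at least $\eta$, or all of $\cD_{g'}(t)$ if there is none. This segment has weight at most $\eta+o(1)$ and mass at least $\eta\ms\cD_{g'}(t)$. So every $\Sigma(t)$ containing it satisfies condition (a) of Lemma~\ref{lem:flat}.

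Let $\Sigma(t)$ be the union of this segment, the $\eta$-tail and $\cD_g(t)$. Lemma~\ref{lem:flat} gives $s_g+2\eta\ge2/d$, and hence $s_g\ge2/d$. If $\cD_g$ were a union of at most two flat sets on some refinement, we could leave it out of $\Sigma(t)$ and obtain $2\eta\ge2/d$ for every $\eta>0$. So it is not such a union.

In particular, there cannot be two inactive roots. Since $d\ge4$, every pair of roots has an active root outside it, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:large}
The case $\lambda=\infty$ is impossible.
\end{prop}

\begin{proof}
Let $g$ be an irreducible cubic factor with $W_g\le3/d$ if there is one. Otherwise let $g$ be the product of all irreducible factors of degree at most $2$. Put $n=\deg g$, $W=W_g$ and $s=s_g$. In both cases $n\ge3$ and $W\le n/d$.

We apply Lemma~\ref{lem:small} to $g$ in the first case, and to $\lfloor n/2\rfloor$ coprime factors of degree $2$ dividing $g$ in the second. This shows that
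$$
s\ge\frac{n-1}d\ge\frac{n-1}nW,
$$
and that $\cD_g$ is not flat on any refinement. Put
$$
y_1=\frac{2W/n-(W-s)}s,\qquad y_2=\frac{2W/n}s.
$$
Then $0<y_1<1$, $0<y_2\le1$, and
\begin{equation}\label{eq:mix}
\frac2ny_1+\Bigl(1-\frac2n\Bigr)y_2=\frac2n.
\end{equation}

For $0\le y\le1$, let $M_t(y)$ be the mass of the initial segment of $\cD_g(t)$ that makes up the fraction $y$ of its weight, interpolated linearly between primes. This function is concave. So is $\Delta_t(y)=M_t(y)-yM_t(1)$, which vanishes at $0$ and $1$. Let $\kappa_t=M_t(1)/\wt\cD_g(t)$, which converges to a constant. Concavity gives
$$
\sum_{\fp\in\cD_g(t)}|\ms(\fp)-\kappa_t\wt(\fp)|=2\max_y\Delta_t(y)\le\frac{2\Delta_t(y_1)}{\min\{y_1,1-y_1\}}.
$$
Since $\cD_g$ is not flat, the limit $\Delta$ of $\Delta_t(y_1)$ is positive.

Let $\sigma$, $\mu$ and $M$ be the limits of $\sigma_g(t)$, of the mass of the large primes in $\cP_g(t)$, and of $M_t(1)$. By \eqref{eq:mass}, $\sigma+\mu+M=n$. Consider two selections, each of limiting weight $2W/n\le2/d$. The first consists of the large primes of $\cP_g(t)$ and the initial fraction $y_1$ of $\cD_g(t)$. The second consists of the initial fraction $y_2$ of $\cD_g(t)$. With $\sigma$ added, their limiting masses are at least
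$$
N_1=\sigma+\mu+y_1M+\Delta\qquad\text{and}\qquad N_2=\sigma+y_2M.
$$
By \eqref{eq:mix},
$$
\frac2nN_1+\Bigl(1-\frac2n\Bigr)N_2=\sigma+\frac2n(\mu+M+\Delta)>2.
$$
So $(1-\eta)N_i>2$ for some $i\in\{1,2\}$ and some $\eta>0$.

In the $i$-th selection replace $y_i$ by $(1-\eta)y_i$, and round the initial segment up to a whole number of primes. The rounding adds weight $o(1)$. The resulting sets $\Sigma(t)$ have limiting weight less than $2/d$, and by concavity
$$
\sigma_g(t)+\ms\Sigma(t)\ge(1-\eta)N_i-o(1).
$$
After fixing $\Sigma(t)$, at least two points $t\ne t'$ remain. By \eqref{eq:close} they satisfy $\sum_w\ell_w(t-t')\ge((1-\eta)N_i-o(1))h_0$. This contradicts \eqref{eq:liouville}.
\end{proof}

Propositions~\ref{prop:poly} and~\ref{prop:large} together prove Theorem~\ref{thm:sparse}.

\section{Points of bounded conductor on modular curves}

Let $G$ and $K$ be as in Theorem~\ref{thm:intro}, put $e=e(G)$, and identify $X_G$ with $\P^1$ over $K$. By \cite[Lemma~4.1]{BN}, the morphism $X_G\to X(1)=\P(4,6)$ is given by binary forms $c_4,c_6$ of degrees $4e,6e$ without a common zero. A non-cuspidal point $t$ corresponds to the curve
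$$
E_t\colon y^2=x^3-27c_4(t_0,t_1)x-54c_6(t_0,t_1).
$$
Let $F$ be the product of the distinct irreducible factors of $c_4^3-c_6^2$. Its zeros are the cusps.

The $j$-map has degree $12e$. As $Y_G$ is a scheme and is \'etale over $Y(1)$, the $j$-map has ramification index $3$ above $0$ and $2$ above $1728$, and is unramified elsewhere on $Y_G$. With $d=\deg F$, the Riemann--Hurwitz formula reads $-2=-24e+8e+6e+(12e-d)$. Hence
$$
d=2e+2\ge4.
$$
The hypothesis on the cusps now says that $F$ is admissible.

\begin{lemma}\label{lem:conductor}
For $S$ large enough, $t\mapsto N(E_t)$ is a radical function on $U(K)$.
\end{lemma}

\begin{proof}
Outside a suitable set $S$, the forms $c_4$ and $c_6$ have no common zero modulo $\fp$. Then $E_t$ has multiplicative reduction if $e_\fp(t)>0$, and good reduction otherwise. So the part of $N(E_t)$ outside $S$ is $R(t)$.

Let $\fp\in S$ be finite. The conductor exponent of $E_t$ at $\fp$ is locally constant on $U(K_\fp)$, because a run of Tate's algorithm depends only on the coefficients modulo some power of $\fp$. Near a zero of $F$ in $\P^1(K_\fp)$, the $j$-invariant is not integral. There $E_t$ is the twist of a Tate curve by the square class of $-c_4/c_6$ \cite[Section~V.5]{Sil}, and its conductor exponent depends only on this class. The class is constant near the zero, since $c_4$ and $c_6$ have even degree and do not vanish there. So the conductor exponent extends to a locally constant function on $\P^1(K_\fp)$.
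\end{proof}

Let $\nu$ be the number of automorphisms $\tau$ of $\P^1_K$ such that $E_{\tau(t)}\cong E_t$ over the function field $K(t)$. The following theorem contains Theorem~\ref{thm:intro}.

\begin{tm}\label{thm:final}
Let $G$ and $K$ be as in Theorem~\ref{thm:intro}, and let $g_v$ be the local factors in \eqref{eq:product} for the radical function $N(E_t)$. Then
$$
C_{G,K}(X)\sim\frac{c_K}\nu\Bigl(\prod_v\int_{\P^1(K_v)}g_v^{-1/(e+1)}\,d\omega_v\Bigr)X^{1/(e+1)}\quad\text{as }X\to\infty.
$$
\end{tm}

\begin{proof}
The map $t\mapsto E_t$ sends $U(K)$ onto $\cE_{G,K}$. The triples consisting of $t$, $t'$ and an isomorphism $E_t\to E_{t'}$ form the scheme $U\times_{Y(1)}U$, which is finite \'etale over $U$ through $t$. For $t$ outside a thin set, all $K$-points of this scheme above $t$ lie on components of degree $1$. On such a component $t'=\tau(t)$, where $\tau$ is a rational function with $E_{\tau(t)}\cong E_t$ over $K(t)$. Since $j\circ\tau=j$, the function $\tau$ has degree $1$.

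Thus for $t$ outside a thin set, the fibre of $U(K)\to\cE_{G,K}$ through $t$ consists of the $\nu$ distinct points $\tau(t)$. The result follows from Lemma~\ref{lem:conductor} and Theorem~\ref{thm:count}.
\end{proof}

\begin{remark}
Lemma~\ref{lem:conductor} uses only that $c_4$ and $c_6$ have no common zero. So Theorem~\ref{thm:count} counts by conductor the fibres of any semistable elliptic surface over $\P^1_K$ whose singular fibres are cut out by an admissible form.
\end{remark}

\section{Examples}

Table~\ref{table} lists the groups of Theorem~\ref{thm:torsion}. For each of them the stack $X_1(m,n)$ is a projective line, and the values of $e$ are taken from \cite[Table~1]{BN}. For the ten groups that occur over $\Q$, the cusps in Kubert's parametrization \cite[Table~3]{Kubert} are $\infty$ and the roots of the polynomial shown. For the last four groups we have $\Q(\zeta_n)=\Q(\zeta_m)$, so all cusps are rational over $\Q(\zeta_m)$.

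\begin{table}[ht]
\footnotesize
\begin{tabular}{|c|c|c|l|}
\hline
$(m,n)$ & $e$ & $2/d$ & finite cusps\\
\hline
$(1,5)$ & 1 & $1/2$ & $t(t^2-11t-1)$\\
$(1,6)$ & 1 & $1/2$ & $t(t+1)(9t+1)$\\
$(1,7)$ & 2 & $1/3$ & $t(t-1)(t^3-8t^2+5t+1)$\\
$(1,8)$ & 2 & $1/3$ & $t(t-1)(2t-1)(8t^2-8t+1)$\\
$(1,9)$ & 3 & $1/4$ & $t(t-1)(t^2-t+1)(t^3-6t^2+3t+1)$\\
$(1,10)$ & 3 & $1/4$ & $t(t-1)(2t-1)(t^2-3t+1)(4t^2-2t-1)$\\
$(1,12)$ & 4 & $1/5$ & $t(t-1)(2t-1)(2t^2-2t+1)(3t^2-3t+1)(6t^2-6t+1)$\\
$(2,4)$ & 1 & $1/2$ & $t(4t-1)(4t+1)$\\
$(2,6)$ & 2 & $1/3$ & $(t+3)(t-1)(t-3)(t-5)(t-9)$\\
$(2,8)$ & 4 & $1/5$ & $t(2t+1)(4t+1)(8t^2-1)(8t^2+4t+1)(8t^2+8t+1)$\\
\hline
$(3,3)$ & 1 & $1/2$ & rational over $\Q(\zeta_3)$\\
$(3,6)$ & 3 & $1/4$ & rational over $\Q(\zeta_3)$\\
$(4,4)$ & 2 & $1/3$ & rational over $\Q(\zeta_4)$\\
$(5,5)$ & 5 & $1/6$ & rational over $\Q(\zeta_5)$\\
\hline
\end{tabular}
\medskip
\caption{The groups $\Z/m\Z\times\Z/n\Z$ of Theorem~\ref{thm:torsion}.}
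\label{table}
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
By Table~\ref{table}, the form $F$ is admissible over $\Q(\zeta_m)$. Admissibility is preserved by field extensions. So Theorem~\ref{thm:final} counts the curves over $K$ whose torsion subgroup contains $T$.

The geometric monodromy group of the family contains $\bigl(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}1&0\\n&1\end{smallmatrix}\bigr)$. These matrices have exactly $mn$ common fixed points in $(\Q/\Z)^2$. Hence the group of torsion sections is $T$. By Merel's theorem \cite{Merel}, a single integer $r$ kills $E_t(K)_{\mathrm{tor}}$ for all $t$. For $t$ outside a thin set, the $K$-points above $t$ of the $r$-torsion scheme of the family lie on sections, so $E_t(K)_{\mathrm{tor}}\cong T$. By Theorem~\ref{thm:count}, the thin set is negligible.
\end{proof}

\section{Future work}

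We have not treated the torsion groups of order at most $4$, whose moduli stacks are weighted projective lines with non-trivial weights. Nor have we treated the modular curves of genus $1$.

Our argument by contradiction does not give a value of $\delta$ in Theorem~\ref{thm:sparse}, and it would be interesting to find one. It would also be interesting to allow cusps of degree greater than $3$. For an arbitrary form $F$, the conclusion of Theorem~\ref{thm:sparse} would contain a power saving in the squarefree sieve for $F$.

\appendix

\section{An inequality of Thue type}

We keep the notation $\ell_w$ and $h$ of Section~\ref{sec:setup}, with $\ell_w(0)=\infty$. The proof below is the classical argument with Siegel's lemma and a Wronskian. We give it in full because we need all places at once, with no loss depending on their norms.

\begin{lemma}\label{lem:thue}
Let $k\ge D\ge4$ and $M\ge1$ be integers with $4\mid D$. Let $\alpha,\beta\in L^\times$ with $\beta\ne1$. Then
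$$
\sum_w\min\Bigl\{\frac{DM}4\ell_w(\beta-1),\ \ell_w(\alpha\beta^{-k}-1)\Bigr\}\le Mh(\alpha)+Dh(\beta)+O(kM),
$$
where the implied constant depends only on $L$.
\end{lemma}

\begin{proof}
Below, $n=i+kj$ runs over the $DM$ distinct integers with $0\le i<D$ and $0\le j<M$. Consider the $3DM/4$ equations $\sum_nc_n\binom nr=0$ for $0\le r<3DM/4$. Their coefficients are at most $2^{kM}$. By Siegel's lemma they have a non-zero integer solution with $|c_n|\le e^{O(kM)}$. The polynomial
$$
P(y)=\sum_nc_ny^n=\sum_jy^{kj}A_j(y),\qquad\deg A_j<D,
$$
then vanishes to order at least $3DM/4$ at $1$. Put $u=\alpha\beta^{-k}$, and let $\tau$ be the order of vanishing at $\beta$ of the non-zero polynomial
$$
\widetilde P(y)=\sum_ju^jy^{kj}A_j(y).
$$

Suppose that $s$ of the $A_j$ are non-zero. The corresponding polynomials $y^{kj}A_j(y)$ are linearly independent, so their Wronskian with respect to $y\,d/dy$ is non-zero. It is a power of $y$ times a polynomial of degree at most $s(D-1)$. Both $P$ and $\widetilde P$ lie in the span of these polynomials. So the Wronskian vanishes to order at least $3DM/4-(s-1)$ at $1$, and to order at least $\tau-(s-1)$ at $\beta$. Since $s\le M$, we obtain
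$$
\tau\le DM/4+M\le DM/2.
$$

The number
$$
\xi=\frac{\beta^\tau\widetilde P^{(\tau)}(\beta)}{\tau!}=\sum_nc_n\binom n\tau u^j\beta^n=\sum_nc_n\binom n\tau\alpha^j\beta^i
$$
is non-zero. The last expression gives $h(\xi)\le Mh(\alpha)+Dh(\beta)+O(kM)$.

The polynomial $\sum_nc_n\binom n\tau y^n=y^\tau P^{(\tau)}(y)/\tau!$ is divisible by $(y-1)^{DM/4}$ in $\Z[y]$. Hence
$$
\xi=(\beta-1)^{DM/4}P_1(\beta)+(u-1)P_2(u,\beta),
$$
where $P_1$ and $P_2$ have degree $O(kM)$ and integer coefficients of size $e^{O(kM)}$. Suppose that $\ell_w(\beta-1)$ and $\ell_w(u-1)$ are both positive. Then $\beta$ and $u$ are integral at $w$ if $w$ is finite, and have ordinary absolute value at most $2$ if $w$ is Archimedean. So for every $w$, the number $\ell_w(\xi)$ is at least the minimum in the statement, up to a loss $O(kM)$ at the Archimedean places. Summing over $w$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

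\bibitem{BS} A. Barquero-Sanchez, \emph{Counting elliptic curves over $\Q$ with prescribed torsion by discriminant and conductor}, arXiv:2612.47143.

\bibitem{BBLT} C. Bernert, T. Browning, J. D. Lichtman and J. Ter\"av\"ainen, \emph{Bounds on the exceptional set in the $abc$ conjecture}, arXiv:2410.12234.

\bibitem{Bo} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 20 (1993), 61--89.

\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983), 11--32.

\bibitem{BN} P. Bruin and F. Najman, \emph{Counting elliptic curves with prescribed level structures over number fields}, J. Lond. Math. Soc. (2) 105 (2022), 2415--2435.

\bibitem{Chan} S. Chan, \emph{Almost all elliptic curves with prescribed torsion have Szpiro ratio close to the expected value}, arXiv:2407.13850.

\bibitem{CK} S. Chan and P. Koymans, \emph{Counting elliptic curves by discriminant}, arXiv:2611.31390.

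\bibitem{CKV} J. Cullinan, M. Kenney and J. Voight, \emph{On a probabilistic local-global principle for torsion on elliptic curves}, J. Th\'eor. Nombres Bordeaux 34 (2022), 41--90.

\bibitem{Gr} G. Greaves, \emph{Power-free values of binary forms}, Quart. J. Math. Oxford (2) 43 (1992), 45--65.

\bibitem{Gy} K. Gy\H{o}ry, \emph{On the $abc$ conjecture in algebraic number fields}, Acta Arith. 133 (2008), 281--295.

\bibitem{HS} R. Harron and A. Snowden, \emph{Counting elliptic curves with prescribed torsion}, J. Reine Angew. Math. 729 (2017), 151--170.

\bibitem{JOP} K. Jeong, G. Oh and J. Park, \emph{Counting elliptic curves over $\Q$ by conductor}, arXiv:2612.24983.

\bibitem{Kane} D. M. Kane, \emph{On the number of ABC solutions with restricted radical sizes}, J. Number Theory 154 (2015), 32--43.

\bibitem{Kubert} D. S. Kubert, \emph{Universal bounds on the torsion of elliptic curves}, Proc. London Math. Soc. (3) 33 (1976), 193--237.

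\bibitem{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{Peyre} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

\bibitem{Ph} T. Phillips, \emph{Points of bounded height in images of morphisms of weighted projective stacks with applications to counting elliptic curves}, arXiv:2201.10624.

\bibitem{Sch} S. H. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France 107 (1979), 433--449.

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{SSW} A. N. Shankar, A. Shankar and X. Wang, \emph{Large families of elliptic curves ordered by conductor}, Compos. Math. 157 (2021), 1538--1583.

\bibitem{Sil} J. H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.

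\bibitem{Toth} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica 35 (2015), 95--126.

\bibitem{Xiao} S. Y. Xiao, \emph{Elliptic curves with a rational $2$-torsion point ordered by conductor and the boundedness of average rank}, arXiv:2303.16476.

\bibitem{Zahl} J. Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\R^4$}, Discrete Comput. Geom. 54 (2015), 513--572.

\end{thebibliography}

\end{document}
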